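\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\g{\gamma}
\def\l{\lambda}
\def\e{\epsilon}
\def\p{\partial}
\def\rd{\,{\rm d}}
\def\tr{{\rm tr}\,}
\def\cl{{\rm cl}}
\def\per{{\rm per}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}

\begin{document}

\title[Higher order Lieb--Thirring inequalities]
{Central Affine Curves and Sharp Lieb--Thirring Inequalities of Higher Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $n=2l$ be an even positive integer, and let $V$ be a real function in $L^q(\R)$ for some $1\le q<\infty$. The quadratic form $\int(|y_x^{(l)}|^2-V|y|^2)\rd x$ on the Sobolev space $W^{l,2}(\R)$ defines a self-adjoint operator
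$$H_V=(-1)^l\p_x^n-V.$$
Its negative spectrum consists of eigenvalues $E_1\le E_2\le\cdots$, which we list with multiplicity. For $s>0$, the {\it Riesz mean\/} of order $s$ and its {\it semiclassical value\/} are
\begin{align*}
S_s(V)&=\sum_j|E_j|^s,\\
S_s^\cl(V)&=\frac1{2\pi}\iint(V(x)-p^n)_+^s\rd p\rd x=L_{s,n}\int V_+^{s+\frac1n}\rd x,
\end{align*}
where $a_+=\max(a,0)$ and
$$L_{s,n}=\frac{\Gamma(s+1)\Gamma(1+\frac1n)}{\pi\,\Gamma(s+1+\frac1n)}.$$

A {\it Lieb--Thirring inequality\/} is a bound $S_s(V)\le C\int V_+^{s+1/n}\rd x$ with $C$ independent of $V$. Such a bound exists for $s\ge1-\frac1n$ (cf. \cite{LT76}, \cite{NW96}), and necessarily $C\ge L_{s,n}$. The basic question is whether one can take $C=L_{s,n}$, that is, whether
\begin{equation}\label{lt}
S_s(V)\le S_s^\cl(V)\quad\text{for all }V.
\end{equation}
For the Schr\"odinger operator, $n=2$, this is true exactly when $s\ge\frac32$. For $n\ge4$, to our knowledge, the best constant has not been found for any $s$.

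We approach \eqref{lt} through curves. A curve $\g$ in $\R^n$ with
\begin{equation}\label{det}
\det(\g,\g_x,\ldots,\g_x^{(n-1)})=1
\end{equation}
satisfies a unique equation $\g_x^{(n)}=u_1\g+\cdots+u_{n-1}\g_x^{(n-2)}$. The $u_j$ are its {\it central affine curvatures}, and $g=(\g,\ldots,\g_x^{(n-1)})$ is its {\it central affine frame}. Terng and Wu \cite{TW14} identify the structure equation of this frame with the Lax operator of the Gelfand--Dickey hierarchy, and so transport the theory of $n$-th order operators to curves. We use their notation for curves and frames. The equation $H_Vy=\l y$ defines a curve with
$$u_1=(-1)^l(\l+V),\qquad u_2=\cdots=u_{n-1}=0.$$
If $\l>0$ and $V\ge0$, then $u_1$ has a fixed sign. This sign forces the osculating planes of dimensions $l-1$ and $l+1$ to grow at least at the semiclassical rate, and these two planes together control the perturbation determinant of $H_V$.

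Our main results, valid for every even $n\ge4$, are the following.

\begin{enumerate}
\item[(a)] Inequality \eqref{lt} holds for all $s\ge\frac32$ (Theorem \ref{upper}). For example, the negative eigenvalues of $\p_x^4-V$ satisfy
\begin{equation}\label{74}
\sum_j|E_j|^{7/4}\le\frac{21\sqrt2}{128}\int V_+^2\rd x.
\end{equation}
\item[(b)] For $s=\frac12$ and $V\ge0$ the opposite inequality holds, namely $S_{1/2}(V)\ge S_{1/2}^\cl(V)$ (Theorem \ref{lower}).
\item[(c)] The constants in (a) and (b) are the best possible (Theorem \ref{sharp}).
\item[(d)] The exponents $s$ for which \eqref{lt} holds form a half line $[s_n,\infty)$ with $1<s_n\le\frac32$ (Theorem \ref{thr}).
\end{enumerate}

Results (a) and (b) are deduced from three statements about smooth compactly supported potentials $V\ge0$ and their curves:
\begin{enumerate}
\item a sharp lower bound for the growth of the osculating planes of a curve whose only non-zero curvature is $u_1$ (Theorem \ref{grow}),
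\item the modulus of the perturbation determinant on the continuous spectrum is at least its semiclassical value (Theorem \ref{mod}),
\item trace formulas expressing $S^\cl_{3/2}-S_{3/2}$ and $S_{1/2}-S^\cl_{1/2}$ as integrals of a non-negative function (Theorem \ref{trace}).
\end{enumerate}

For $n=2$, result (a) is due to Lieb and Thirring \cite{LT76} and Aizenman and Lieb \cite{AL78}, result (b) is in \cite{Sc78}, and (3) is in \cite{ZF71}. Laptev and Weidl \cite{LW00} extended (a) to the Laplacian in all dimensions. For $n=4$, Hoppe, Laptev and \"Ostensson \cite{HLO06} removed eigenvalues by Darboux transformations and found a trace formula of order $\frac74$ containing the semiclassical constant. It does not yield \eqref{74}, and that question is recorded as open in \cite{FO08}. Non-sharp constants for higher order operators are given in \cite{NW96}, \cite{FO08} and \cite{FHJN21}; see also the survey \cite{Fr21}. We do not determine $s_n$ for $n\ge4$, and we do not treat $(-\Delta)^l$ in dimension two or more.

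Section \ref{fr} relates the central affine frame to the perturbation determinant. Statement (1) is proved in section \ref{os}, and statements (2) and (3) in section \ref{tf}. Section \ref{ineq} contains (a), (b) and an application in higher dimensions. The last section contains (c) and (d).

\section{The central affine frame and the perturbation determinant}\label{fr}

This section has three purposes:
\begin{enumerate}
\item[(i)] to normalize the frame of a curve with one non-zero curvature,
\item[(ii)] to write the perturbation determinant of $H_V$ as a minor of the transition matrix of such a frame,
\item[(iii)] to estimate this determinant for large $|\l|$.
\end{enumerate}

Let $e_1,\ldots,e_n$ be the standard basis of $\R^n$, let $e_{jj'}$ be the matrix units, and put $b=\sum_{j=1}^{n-1}e_{j+1,j}$. The central affine frame satisfies
$$g^{-1}g_x=b+\sum_{j=1}^{n-1}u_je_{jn}.$$
Any smooth functions $u_1,\ldots,u_{n-1}$ are the curvatures of a curve, which is unique up to $SL(n,\R)$ (cf. \cite{TW14}). The coordinates of $\g$ are a basis of solutions of the scalar equation with these coefficients.

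\begin{defn}
Let $\e=\pm1$. A smooth curve satisfying \eqref{det} is {\it of type $\e$\/} if $\e u_1>0$ and $u_2=\cdots=u_{n-1}=0$. For such a curve put $\rho=|u_1|^{1/n}$. Its {\it balanced frame\/} is $f=(f_1,\ldots,f_n)$, where
$$f_j=\rho^{\delta_j}\g_x^{(j-1)},\qquad \delta_j=\tfrac{n+1}2-j.$$
\end{defn}

Differentiating the columns of $f$ and using $\g_x^{(n)}=\e\rho^n\g$, we get
\begin{equation}\label{bal}
f^{-1}f_x=\rho J+\frac{\rho_x}{\rho}\,{\rm diag}(\delta_1,\ldots,\delta_n),\qquad J=b+\e e_{1n}.
\end{equation}
The matrix $J$ is orthogonal. For $\zeta^n=\e$ the vector
$$w_\zeta=n^{-1/2}(1,\zeta^{-1},\ldots,\zeta^{1-n})^t$$
satisfies $Jw_\zeta=\zeta w_\zeta$ and $J^tw_\zeta=\bar\zeta w_\zeta$. These $n$ vectors are an orthonormal basis of $\C^n$. The {\it transition matrix\/} of $\g$ over an interval $[x_0,x_1]$ is
\begin{equation}\label{P}
P(\zeta,\zeta')=w_\zeta^*\,f(x_0)^{-1}f(x_1)\,w_{\zeta'}.
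\end{equation}

For the rest of this section $n=2l$, and $V\ge0$ is smooth with compact support in $(x_0,x_1)$. Put
$$\zeta_a=e^{\pi i(2a-l)/n},\qquad a\in\Z/n\Z.$$
These are the $n$-th roots of $(-1)^l$, and $\bar\zeta_a=\zeta_{l-a}$. For $k\in\C\setminus\{0\}$, let $y_{a'}$ be the solution of
\begin{equation}\label{ode}
y_x^{(n)}=(-1)^l(k^n+V)y
\end{equation}
that equals $e^{k\zeta_{a'}x}$ for $x\le x_0$. Define $T_{aa'}=T_{aa'}(k)$ by
$$y_{a'}(x)=\sum_aT_{aa'}e^{k\zeta_ax},\qquad x\ge x_1.$$
Write $T[a,a']$ for the principal minor of $T$ with indices $a,a+1,\ldots,a'$, and set
$$D(k)=T[0,l-1].$$
Solutions of \eqref{ode} are entire in $k$, and the inverse of the Vandermonde matrix of the $k\zeta_a$ has a pole only at $k=0$. So $D$ is holomorphic on $\C\setminus\{0\}$, with at most a pole at $0$.

\begin{prop}\label{PT}
Let $k>0$, and let $\g$ be a curve of type $(-1)^l$ with $\rho=(k^n+V)^{1/n}$. Then
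\begin{enumerate}
\item[(i)] $P(\zeta_{a'},\zeta_a)=e^{-k\zeta_{a'}x_0}\,T_{aa'}\,e^{k\zeta_ax_1}$,
\item[(ii)] $\overline{T_{aa'}}=T_{l-a,\,l-a'}$.
\end{enumerate}
\end{prop}

\begin{proof}
Every solution $y$ of \eqref{ode} equals $\xi\g$ for a constant row vector $\xi$, and $\xi f$ has entries $\rho^{\delta_j}y_x^{(j-1)}$. Off the support of $V$ we have $\rho=k$. There the row belonging to $e^{k\zeta x}$ is $\sqrt n\,k^{(n-1)/2}e^{k\zeta x}w_\zeta^*$. Applying this to $y_{a'}$ at both ends gives
$$e^{k\zeta_{a'}x_0}\,w_{\zeta_{a'}}^*f(x_0)^{-1}f(x_1)=\sum_aT_{aa'}e^{k\zeta_ax_1}w_{\zeta_a}^*,$$
which is (i). Equation \eqref{ode} is real, so $\bar y_{a'}=y_{l-a'}$. This gives (ii).
\end{proof}

The sector $0<\arg k<\frac{2\pi}n$ corresponds to $\l=k^n\in\C\setminus[0,\infty)$. For such $\l$ the operator
$$B(\l)=V^{1/2}(H_0-\l)^{-1}V^{1/2}$$
is of trace class, and $\det(1-B(\l))$ is the {\it perturbation determinant}. It is holomorphic in $\l$ and real for $\l<0$. Its zeros in $\C\setminus[0,\infty)$ are the eigenvalues $E_j$, and the order of each zero is the multiplicity (cf. \cite[Ch.~8]{Ya92}). The next formula is known (cf. \cite{OY12}). We include a proof to fix the normalization.

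\begin{prop}\label{fred}
If $0<\arg k<\frac{2\pi}n$, then $D(k)=\det(1-B(k^n))$.
\end{prop}

\begin{proof}
Put $c_a=(-1)^ln^{-1}(k\zeta_a)^{1-n}$. Let $G_0(x)=\sum_ac_ae^{k\zeta_ax}$ for $x>0$ and $G_0(x)=0$ for $x\le0$. Then $G_0$ is a fundamental solution of $H_0-k^n$. In the sector, $\Re(k\zeta_a)$ is positive for $0\le a\le l-1$ and negative for the other $a$. So the decaying fundamental solution is
\begin{equation}\label{G}
G(x)=G_0(x)-\sum_{a=0}^{l-1}c_ae^{k\zeta_ax}.
\end{equation}

Denote by the same letters the operators on $L^2(x_0,x_1)$ with kernels $G_0(x-x')$ and $G(x-x')$. They map into $W^{n,2}(x_0,x_1)$, so they are of trace class, and $\det(1-B)=\det(1-GV)$. Since $G_0V$ is a Volterra operator, $\det(1-G_0V)=1$. Also $y_{a'}=(1-G_0V)^{-1}e^{k\zeta_{a'}x}$, and the integral equation for $y_{a'}$, read at $x\ge x_1$, gives
$$T_{aa'}=\delta_{aa'}+c_a\int e^{-k\zeta_ax}Vy_{a'}\rd x.$$
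By \eqref{G}, $(1-G_0V)^{-1}(1-GV)$ is the operator
$$\phi\mapsto\phi+\sum_{a=0}^{l-1}c_a\,y_a\int e^{-k\zeta_ax}V\phi\rd x.$$
Its determinant is $\det(T_{aa'})_{0\le a,a'\le l-1}$.
\end{proof}

In particular $D\not\equiv0$. Since $D$ is meromorphic at $0$, the operator $H_V$ has finitely many negative eigenvalues. Below, $\l^{1/n}$ and $(-\l)^{1/n}$ denote principal branches.

\begin{prop}\label{asy}
On the half plane $\Im\l>0$ there is a holomorphic branch of $\log D(\l^{1/n})$ such that, uniformly as $|\l|\to\infty$,
$$\log D(\l^{1/n})=-\frac{(-\l)^{\frac1n-1}}{n\sin\frac\pi n}\int V\rd x+O\big(|\l|^{-2+\frac1n}\big).$$
\end{prop}

\begin{proof}
The determinant has no zeros in this half plane. The function $G$ is the inverse Fourier transform of $(p^n-\l)^{-1}$. So it is even, and by \eqref{G}
$$G(x)=-\sum_{a=0}^{l-1}c_ae^{-k\zeta_a|x|},\qquad
G(0)=\frac1{2\pi}\int\frac{\rd p}{p^n-\l}=\frac{(-\l)^{\frac1n-1}}{n\sin\frac\pi n}.$$
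Hence $|G|\le|k|^{1-n}$, and the Hilbert--Schmidt norm of $B$ is $O(|k|^{1-n})$. For large $|k|$ we can therefore choose the branch so that
$$\log D=-\tr B-\tfrac12\tr B^2+O(|k|^{3-3n}).$$
Here $\tr B=G(0)\int V\rd x$. Moreover $\tr B^2=2\int_0^\infty G^2\Phi\rd x$, where $\Phi(x)=\int V(x')V(x+x')\rd x'$ is smooth with compact support. For $0\le a,a'\le l-1$, the number $k(\zeta_a+\zeta_{a'})$ has positive real part and modulus at least $2|k|\sin\frac\pi n$. One integration by parts in each term of $G^2$ gives $\tr B^2=O(|k|^{1-2n})$. Finally, $3-3n\le1-2n$.
\end{proof}

\section{Growth of osculating planes}\label{os}

In this section $n\ge2$ is arbitrary, $1\le m\le n-1$, and $\e=(-1)^{m-1}$. We
\begin{enumerate}
\item[(i)] check that the exterior products of $m$ vectors of the balanced frame satisfy a linear system with non-negative off-diagonal coefficients,
\item[(ii)] derive a lower bound for one $m\times m$ minor of the transition matrix.
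\end{enumerate}
The sign pattern in (i) is classical (cf. \cite{Sw70}, \cite{MS90}). The positive vector below is the cyclically symmetric point of the positive Grassmannian (cf. \cite{Ka19}). Averaging logarithms against a Perron vector is a known device for positive systems (cf. \cite{CGP07}).

For $K=\{j_1<\cdots<j_m\}\subset\{1,\ldots,n\}$ put
$$e_K=e_{j_1}\wedge\cdots\wedge e_{j_m},\qquad \delta_K=\delta_{j_1}+\cdots+\delta_{j_m}.$$
Let $M$ be the extension of $J$ to $\Lambda^m\R^n$ as a derivation, with $Me_K=\sum_IM_{IK}e_I$. Set
$$\eta_r=e^{\pi i(m+1-2r)/n}\quad(1\le r\le m),\qquad
\beta_m=\sum_{r=1}^m\eta_r=\frac{\sin\frac{m\pi}n}{\sin\frac\pi n}.$$
Note that $\eta_r^n=\e$.

\begin{lem}\label{perron}
\begin{enumerate}
\item[(i)] $M_{IK}=1$ if $I$ is obtained from $K$ by replacing one element $j$ by $j+1$ modulo $n$, and $M_{IK}=0$ otherwise.
\item[(ii)] $w_{\eta_1}\wedge\cdots\wedge w_{\eta_m}=i^{m(m-1)/2}\,v$, where $v=\sum_Kv_Ke_K$ is a real unit vector with all $v_K>0$.
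\item[(iii)] $Mv=M^tv=\beta_mv$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $Je_j=e_{j+1}$ for $j<n$ and $Je_n=\e e_1$. Only the second case needs a reordering of the factors. It contributes the sign $(-1)^{m-1}$, which cancels $\e$.

(ii) Put $\xi_t=e^{\pi i(j_t-1)/n}$. The $K$-coordinate of the exterior product is $n^{-m/2}\det(\xi_t^{2r-m-1})_{r,t}$. By Vandermonde's formula this equals
$$n^{-m/2}\prod_{t<t'}\Big(\frac{\xi_{t'}}{\xi_t}-\frac{\xi_t}{\xi_{t'}}\Big)
=n^{-m/2}\prod_{t<t'}2i\sin\frac{\pi(j_{t'}-j_t)}n,$$
and all the sines are positive. The norm is $1$ because the $w_{\eta_r}$ are orthonormal.

(iii) This follows from $Jw_\eta=\eta w_\eta$ and $J^tw_\eta=\bar\eta w_\eta$, since $\beta_m$ is real.
\end{proof}

\begin{thm}\label{grow} {\rm [Growth of osculating $m$-planes]}

\noindent Let $\g$ be a curve of type $(-1)^{m-1}$ with $\rho(x_0)=\rho(x_1)$, and let $P$ be its transition matrix over $[x_0,x_1]$. Then $\det(P(\eta_r,\eta_{r'}))_{1\le r,r'\le m}$ is real, and
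\begin{equation}\label{gr}
\det\big(P(\eta_r,\eta_{r'})\big)\ge\exp\Big(\beta_m\int_{x_0}^{x_1}\rho\rd x\Big).
\end{equation}
Equality holds only if $\rho$ is constant on $[x_0,x_1]$.
\end{thm}

\begin{proof}
Define real functions
$$z_K(x)=v^t\,\Lambda^m\big(f(x_0)^{-1}f(x)\big)\,e_K.$$
Thus $z_K$ is a fixed $m$-form evaluated on $f_{j_1},\ldots,f_{j_m}$. We have $z_K(x_0)=v_K$, and \eqref{bal} gives
\begin{equation}\label{z}
(z_K)_x=\rho\sum_Iz_IM_{IK}+\delta_K\frac{\rho_x}\rho z_K.
\end{equation}
As long as all $z_I$ are positive, each $\rho^{-\delta_K}z_K$ is non-decreasing. So all $z_K$ are positive on $[x_0,x_1]$.

Put $h_K=z_K/v_K$ and $\pi_{IK}=v_IM_{IK}v_K\ge0$. Lemma \ref{perron} (iii) says that
\begin{equation}\label{flow}
\sum_K\pi_{IK}=\beta_mv_I^2,\qquad\sum_I\pi_{IK}=\beta_mv_K^2.
\end{equation}
Let $\Theta=\sum_Kv_K^2\log h_K$ and $\bar\delta=\sum_Kv_K^2\delta_K$. By \eqref{z},
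$$\Theta_x=\rho\sum_{I,K}\pi_{IK}\frac{h_I}{h_K}+\bar\delta\,(\log\rho)_x.$$
The inequality $t\ge1+\log t$ and \eqref{flow} give
\begin{equation}\label{am}
\sum_{I,K}\pi_{IK}\frac{h_I}{h_K}\ge\sum_{I,K}\pi_{IK}(1+\log h_I-\log h_K)=\beta_m.
\end{equation}
Since $\Theta(x_0)=0$ and $\rho(x_0)=\rho(x_1)$, we obtain $\Theta(x_1)\ge\beta_m\int_{x_0}^{x_1}\rho\rd x$. By Lemma \ref{perron} (ii) and Jensen's inequality,
$$\det\big(P(\eta_r,\eta_{r'})\big)=\sum_Kz_K(x_1)v_K=\sum_Kv_K^2h_K(x_1)\ge e^{\Theta(x_1)}.$$
This proves \eqref{gr}.

Suppose equality holds. Then \eqref{am} is an equality on $[x_0,x_1]$, so $h_I\equiv h_K$ whenever $M_{IK}=1$. Equation \eqref{z} becomes $(\log h_K)_x=\beta_m\rho+\delta_K(\log\rho)_x$ for every $K$. Choose $I,K$ with $M_{IK}=1$. Then $\delta_I\ne\delta_K$, and hence $\rho_x\equiv0$.
\end{proof}

\begin{eg}
For $n=4$ and $m=1$ we have $v=\frac12(1,1,1,1)^t$ and $\beta_1=1$. If $y^{(4)}=\rho^4y$ and $y,y',y'',y'''$ are positive at $x_0$, then they stay positive. In this case \eqref{am} is the inequality of arithmetic and geometric means,
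$$\big(\log(yy'y''y''')\big)'=\frac{y'}y+\frac{y''}{y'}+\frac{y'''}{y''}+\frac{\rho^4y}{y'''}\ge4\rho.$$
\end{eg}

\begin{eg}For $n=6$ and $m=2$ the equation is $y^{(6)}=-\rho^6y$. The positive quantities are now the fifteen $2\times2$ Wronskian minors of a pair of solutions. We have $v_{\{j,j'\}}=\frac13\sin\frac{\pi(j'-j)}6$ and $\beta_2=\sqrt3$.
\end{eg}

\section{Trace formulas}\label{tf}

In this section $n=2l\ge4$, and $V\ge0$ is smooth with compact support. We
\begin{enumerate}
\item[(i)] bound $|D(k)|$ from below for $k>0$,
\item[(ii)] compare $\log D$ with its semiclassical value by a contour integral.
\end{enumerate}

Theorem \ref{grow} does not apply to the $l\times l$ minor $D$, because the relevant curve has type $(-1)^l$. It does apply to the two neighboring sizes.

\begin{thm}\label{mod} {\rm [Lower bound for the perturbation determinant]}

\noindent For $\l>0$ put
$$w(\l)=\log|D(\l^{1/n})|-\cot\frac\pi n\int\big((\l+V)^{1/n}-\l^{1/n}\big)\rd x.$$
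Then $w(\l)\ge0$, and $w(\l)>0$ unless $V\equiv0$.
\end{thm}

\begin{proof}
Let $k=\l^{1/n}$, and let $\g$ be the curve in Proposition \ref{PT}. Then $\rho(x_0)=\rho(x_1)=k$. For $m=l-1$ and $m=l+1$ we have $1\le m\le n-1$, the curve has type $(-1)^{m-1}$, and $\beta_m=\cot\frac\pi n$. The set $\{\eta_r\}$ equals $\{\zeta_1,\ldots,\zeta_{l-1}\}$ for $m=l-1$, and $\{\zeta_0,\ldots,\zeta_l\}$ for $m=l+1$. By Proposition \ref{PT} (i), the minor in \eqref{gr} is $e^{\beta_mk(x_1-x_0)}$ times $T[1,l-1]$ or $T[0,l]$ respectively. So both of these numbers are real, and
\begin{equation}\label{two}
\min\big(T[1,l-1],\,T[0,l]\big)\ge\exp\Big(\cot\frac\pi n\int(\rho-k)\rd x\Big).
\end{equation}
The inequality is strict unless $V\equiv0$.

Let $X$ be the minor of $T$ with rows $0,\ldots,l-1$ and columns $1,\ldots,l$. Let $X'$ be the minor with rows $1,\ldots,l$ and columns $0,\ldots,l-1$. The Desnanot--Jacobi identity for $(T_{aa'})_{0\le a,a'\le l}$ reads
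$$T[0,l]\;T[1,l-1]=T[0,l-1]\;T[1,l]-XX'.$$
By Proposition \ref{PT} (ii), conjugation reverses the order of both the rows and the columns of this matrix. So $T[1,l]=\bar D$ and $X'=\bar X$. Therefore
\begin{equation}\label{dj}
|D|^2=T[1,l-1]\;T[0,l]+|X|^2,
\end{equation}
and the theorem follows from \eqref{two}.
\end{proof}

\begin{eg}
For $n=2$, identity \eqref{dj} is $|T_{00}|^2=1+|T_{01}|^2$, and $\cot\frac\pi2=0$. So Theorem \ref{mod} is the higher order form of the fact that a transmission coefficient has modulus at most $1$. For $n=4$ it states that
$$\log|D(k)|\ge\int\big((k^4+V)^{1/4}-k\big)\rd x.$$
\end{eg}

Let $N(\l)$ be the number of eigenvalues of $H_V$ below $\l<0$, and put $N^\cl(\l)=\frac1\pi\int(V+\l)_+^{1/n}\rd x$. Then
\begin{equation}\label{layer}
S_s(V)=s\int_0^\infty t^{s-1}N(-t)\rd t,\qquad
S^\cl_s(V)=s\int_0^\infty t^{s-1}N^\cl(-t)\rd t.
\end{equation}

\begin{thm}\label{trace} {\rm [Trace formulas]}

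\noindent With $w$ as in Theorem \ref{mod},
\begin{align}
S^\cl_{3/2}(V)-S_{3/2}(V)&=\frac3{2\pi}\int_0^\infty\l^{1/2}w(\l)\rd\l,\label{t32}\\
S_{1/2}(V)-S^\cl_{1/2}(V)&=\frac1{2\pi}\int_0^\infty\l^{-1/2}w(\l)\rd\l.\label{t12}
\end{align}
\end{thm}

\begin{proof}
For $\Im\l>0$ define
$$A(\l)=\frac1{\sin\frac\pi n}\int\big((-\l-V)^{1/n}-(-\l)^{1/n}\big)\rd x,\qquad
F(\l)=\log D(\l^{1/n})-A(\l),$$
with the logarithm of Proposition \ref{asy}. Both functions are holomorphic. The binomial expansion of $A$ has the same leading term as $\log D$, with an error of the same order. Hence
\begin{equation}\label{dec}
F(\l)=O\big(|\l|^{-2+\frac1n}\big)\quad\text{as }|\l|\to\infty.
\end{equation}

Next we find the boundary values. The function $A$ extends continuously to the real axis, and $(-t-i0)^{1/n}=e^{-\pi i/n}t^{1/n}$ for $t>0$. So for $\l>0$ we have $\Re A(\l)=\cot\frac\pi n\int((\l+V)^{1/n}-\l^{1/n})\rd x$, and for $\l<0$ we have $\Im A(\l)=-\pi N^\cl(\l)$.

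The function $D(k)$ is meromorphic on $\C$ and has no zeros with $k>0$, by Theorem \ref{mod}. So $\log D(\l^{1/n})$ extends continuously to the real axis, except at the finitely many points $E_j$ and $0$, where it has at most logarithmic singularities. On the negative axis the determinant is real, and its logarithm is real near $-\infty$. When $\l$ passes above a zero of order $\nu$ from left to right, the argument drops by $\nu\pi$. Thus $\Im\log D=-\pi N(\l)$ there. Altogether,
\begin{equation}\label{bv}
\Re F(\l)=w(\l)\quad(\l>0),\qquad
\Im F(\l)=\pi\big(N^\cl(\l)-N(\l)\big)\quad(\l<0),
\end{equation}
the second formula holding away from the $E_j$.

Let $s=\frac12$ or $\frac32$. Apply Cauchy's theorem to $\l^{s-1}F(\l)$ on a large upper half disc, indented at $0$ and at the $E_j$. The small arcs contribute nothing in the limit. By \eqref{dec} neither does the large arc, because $s-2+\frac1n<0$ for $n\ge4$. So
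$$\int_0^\infty\l^{s-1}F(\l)\rd\l+e^{\pi i(s-1)}\int_0^\infty t^{s-1}F(-t)\rd t=0,$$
and both integrals converge absolutely. The factor $e^{\pi i(s-1)}$ is $i$ for $s=\frac32$ and $-i$ for $s=\frac12$. Take real parts and use \eqref{bv} and \eqref{layer}. This gives
\begin{align*}
\int_0^\infty\l^{1/2}w\rd\l+\frac{2\pi}3\big(S_{3/2}-S^\cl_{3/2}\big)&=0,\\
\int_0^\infty\l^{-1/2}w\rd\l-2\pi\big(S_{1/2}-S^\cl_{1/2}\big)&=0.\qedhere
\end{align*}
\end{proof}

Theorems \ref{mod} and \ref{trace} together give the following.

\begin{cor}\label{smooth}
If $V\ge0$ is smooth, has compact support, and is not identically zero, then $S_{3/2}(V)<S^\cl_{3/2}(V)$ and $S_{1/2}(V)>S^\cl_{1/2}(V)$.
\end{cor}

\section{Lieb--Thirring inequalities}\label{ineq}

Let $n\ge4$ be even. In this section we pass from Corollary \ref{smooth} to general potentials and to larger exponents.

Put $E_j(V)=0$ if $H_V$ has fewer than $j$ negative eigenvalues. For $1\le q<\infty$, the inequalities of H\"older and Sobolev give
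$$\Big|\int U|y|^2\rd x\Big|\le C\|U\|_{L^q}\int\big(|y_x^{(l)}|^2+|y|^2\big)\rd x.$$
So, by the min-max principle, each $|E_j(V)|$ is continuous on $L^q(\R)$ and non-decreasing in $V$. We also use the identity behind the argument of Aizenman and Lieb \cite{AL78}: for $s>\sigma>0$ there is a constant $c>0$ with
\begin{equation}\label{al}
a_+^s=c\int_0^\infty t^{s-\sigma-1}(a-t)_+^\sigma\rd t\qquad(a\in\R).
\end{equation}

\begin{thm}\label{upper} {\rm [Semiclassical Lieb--Thirring inequality]}

\noindent If $s\ge\frac32$ and $V\in L^{s+1/n}(\R)$ is real, then
$$\sum_j|E_j|^s\le L_{s,n}\int V_+^{s+\frac1n}\rd x.$$
\end{thm}

\begin{proof}
By monotonicity we may assume $V\ge0$. Let $s=\frac32$ first. Choose smooth compactly supported $V_\nu\ge0$ converging to $V$ in $L^{3/2+1/n}$. Fatou's lemma and Corollary \ref{smooth} give
$$S_{3/2}(V)\le\liminf_\nu S_{3/2}(V_\nu)\le\lim_\nu S^\cl_{3/2}(V_\nu)=S^\cl_{3/2}(V).$$

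Now let $s>\frac32$ and $t>0$. The function $(V-t)_+$ lies in $L^{3/2+1/n}$, and $H_V+t\ge H_{(V-t)_+}$. Hence
$$\sum_j(|E_j|-t)_+^{3/2}\le S_{3/2}\big((V-t)_+\big)\le\frac1{2\pi}\iint(V-p^n-t)_+^{3/2}\rd p\rd x.$$
Multiply by $c\,t^{s-5/2}$, integrate in $t$, and apply \eqref{al} with $\sigma=\frac32$ to both sides.
\end{proof}

\begin{thm}\label{lower} {\rm [Reverse inequality]}

\noindent If $V\ge0$ lies in $L^q(\R)$ for some $1\le q<\infty$, then
$$\sum_j|E_j|^{1/2}\ge L_{1/2,n}\int V^{\frac12+\frac1n}\rd x,$$
where the value $+\infty$ is allowed.
\end{thm}

\begin{proof}
Suppose first that $V$ is bounded with compact support. Its mollifications $V_\nu$ converge to $V$ in $L^1$ and almost everywhere, and they are all dominated by one smooth compactly supported potential. So the number of negative eigenvalues of $H_{V_\nu}$ is bounded, and $S_{1/2}(V_\nu)\to S_{1/2}(V)$. By dominated convergence, $S^\cl_{1/2}(V_\nu)\to S^\cl_{1/2}(V)$. Corollary \ref{smooth} now gives the claim.

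For general $V$, apply this to $\min(V,R)$ restricted to $[-R,R]$. Use the monotonicity of $|E_j|$ on the left, and let $R\to\infty$ on the right.
\end{proof}

\begin{eg}
For $n=4$ we have
$$L_{1/2,4}\approx0.278,\qquad L_{3/2,4}\approx0.238,\qquad
L_{7/4,4}=\frac{\Gamma(\frac{11}4)\Gamma(\frac54)}{2\pi}=\frac{21\sqrt2}{128}.$$
So Theorem \ref{upper} with $s=\frac74$ is \eqref{74}.
\end{eg}

Next we add second order directions. Laptev and Weidl \cite{LW00} proved the following. Let $s\ge\frac32$, and let $W$ be a measurable function on $\R^d$ whose values are non-negative compact operators on a separable Hilbert space, with $\int\tr W^{s+d/2}\rd y<\infty$. Then the Riesz mean of order $s$ of $-\Delta_y-W(y)$ is at most $(2\pi)^{-d}\iint\tr(W(y)-|\xi|^2)_+^s\rd\xi\rd y$.

\begin{cor}
Let $s\ge\frac32$, and let $V(x,y)$ be a real smooth compactly supported function on $\R\times\R^d$. Then the negative eigenvalues of $(-1)^l\p_x^n-\Delta_y-V$ satisfy
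$$\sum_j|E_j|^s\le\frac1{(2\pi)^{d+1}}\int\big(V(x,y)-p^n-|\xi|^2\big)_+^s\rd p\rd\xi\rd x\rd y.$$
\end{cor}

\begin{proof}
Let $W(y)\ge0$ be the negative part of $H_{V(\cdot,y)}$. The operator is bounded below by $-\Delta_y-W(y)$, and $\int\tr W^{s+d/2}\rd y$ is finite by Theorem \ref{upper}. The same theorem, applied to $(V(\cdot,y)-|\xi|^2)_+$, gives
$$\tr\big(W(y)-|\xi|^2\big)_+^s\le\frac1{2\pi}\iint\big(V(x,y)-|\xi|^2-p^n\big)_+^s\rd p\rd x.$$
Insert this in the bound of Laptev and Weidl.
\end{proof}

\section{Sharpness}

In this section we test the inequalities on long pieces of periodic potentials, as was done for $n=2$ in \cite{FGL21}. We show that
\begin{enumerate}
\item the constants in Theorems \ref{upper} and \ref{lower} cannot be improved,
\item inequality \eqref{lt} fails for $s\le1$ and for $s$ slightly larger than $1$.
\end{enumerate}

For a bounded $V\ge0$ supported in $[0,R]$, let $S_s^\per(V)$ be the Riesz mean of $(-1)^l\p_x^n-V$ on $[0,R]$ with periodic boundary conditions.

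\begin{lem}\label{brack}
$|S_s(V)-S_s^\per(V)|\le n\|V\|_\infty^s$ for all $s>0$.
\end{lem}

\begin{proof}
For $\l<0$, let $N$, $N^\per$ and $N^0$ count the eigenvalues below $\l$ on the line, for the periodic problem, and for the problem on $[0,R]$ with $y=\cdots=y_x^{(l-1)}=0$ at both ends. These vanishing conditions define a subspace of codimension $n$ in $W^{l,2}(\R)$. On it, the form is the direct sum of the form counted by $N^0$ and a non-negative form. So $N^0\le N\le N^0+n$. In the same way, $N^0\le N^\per\le N^0+l$. Thus $|N-N^\per|\le n$. Both counts vanish for $\l\le-\|V\|_\infty$, and the first formula of \eqref{layer} holds for each of them.
\end{proof}

\begin{thm}\label{sharp} {\rm [Optimality of the constants]}

\noindent If $V_R$ is the indicator function of $[0,R]$, then $S_s(V_R)/S^\cl_s(V_R)\to1$ as $R\to\infty$, for every $s>0$. Hence the constants in Theorems \ref{upper} and \ref{lower} are the best possible.
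\end{thm}

\begin{proof}
We have $S_s^\cl(V_R)=L_{s,n}R$, and $S_s^\per(V_R)$ is the sum of $(1-p^n)_+^s$ over $p\in\frac{2\pi}R\Z$. This is a Riemann sum, so $S_s^\per(V_R)/R\to L_{s,n}$. Now use Lemma \ref{brack}.
\end{proof}

The proof of the last result is the classical Peierls argument, which opens a gap at the Fermi level.

\begin{thm}\label{thr} {\rm [The semiclassical range]}

\noindent Let $n\ge4$ be even. The set of $s>0$ such that $S_s(V)\le S^\cl_s(V)$ for all bounded compactly supported $V\ge0$ is a half line $[s_n,\infty)$, and $1<s_n\le\frac32$.
\end{thm}

\begin{proof}
Call this set $\Sigma$. It contains $\frac32$ by Theorem \ref{upper}. The argument with \eqref{al} in the proof of that theorem shows that $\sigma\in\Sigma$ and $s>\sigma$ imply $s\in\Sigma$. For each admissible $V$ both sides are continuous in $s$, so $\Sigma$ is closed in $(0,\infty)$. It remains to prove that $1\notin\Sigma$.

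Let $0<\tau<\frac12$ and let $R$ be a positive multiple of $\pi$. Take $V=1+2\tau\cos2x$ on $[0,R]$ and $V=0$ elsewhere. Then
\begin{equation}\label{clp}
S_1^\cl(V)/R=L_{1,n}+O(\tau^2),
\end{equation}
and the left side does not depend on $R$.

For $p\in\frac{2\pi}R\Z$ with $0<p<1$, consider the plane spanned by $e^{ipx}$ and $e^{i(p-2)x}$, and also its complex conjugate. All these planes are mutually orthogonal in $L^2(0,R)$. On each of the two planes belonging to $p$, the periodic form has the matrix
$$\begin{pmatrix}p^n-1&-\tau\\-\tau&(2-p)^n-1\end{pmatrix}.$$
Put $d=\frac12((2-p)^n-p^n)$, so that $0<2d\le n2^n(1-p)$. The lower eigenvalue of the matrix is
$$p^n-1-\big(\sqrt{d^2+\tau^2}-d\big)\le p^n-1-\frac{\tau^2}{n2^n(1-p)+\tau}.$$
Choose a unit eigenvector for it in each plane. These vectors are orthonormal, so $S_1^\per(V)$ is at least minus the sum of their energies. By Lemma \ref{brack},
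\begin{align*}
\liminf_{R\to\infty}\frac{S_1(V)}R&\ge\frac1\pi\int_0^1\Big(1-p^n+\frac{\tau^2}{n2^n(1-p)+\tau}\Big)\rd p\\
&=L_{1,n}+\frac{\tau^2}{\pi n2^n}\log\Big(1+\frac{n2^n}\tau\Big).
\end{align*}
For small $\tau$ this exceeds \eqref{clp}. So $S_1(V)>S_1^\cl(V)$ for such $\tau$ and large $R$.
\end{proof}

\end{document}
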